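\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{\MakeUppercase{Packing, Sliding, and Tilting Squares\\ Just Below an Integer}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a positive integer $N$, the \emph{square packing problem} asks for the side $s(N)$ of the smallest square that holds $N$ non-overlapping, freely rotated unit squares. Clearly, $s(n^2)=n$. How many of these $n^2$ squares can be removed before the container can shrink? The largest $k$ with $s(n^2-k)=n$ was known to lie between a small constant and $O(n^{3/5})$.

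We prove that it is $\Theta(n^{3/8})$, improving both bounds. In particular, for every fixed $k$, the identity $s(n^2-k)=n$ holds for all sufficiently large $n$.

The lower bound rests on a stability property: if $n^2-k$ unit squares are packed in a square of side $n$, then all but $O(nk^{5/3})$ of them are close to cells of the integer grid. The exponent $5/3$ is also best possible.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{packing} of a region of the plane is a family of unit squares contained in it, with pairwise disjoint interiors. The squares need not be axis-parallel. The uncovered parts of the region are the \emph{holes}, and their total area is the \emph{waste}. The smallest side of a square that has a packing of size $N$ is denoted by $s(N)$. We study
\[
d(n):=\max\{k : s(n^2-k)=n\}.
\]
Equivalently, the largest number of unit squares that fit in a square of side less than $n$ is $n^2-d(n)-1$.

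With axis-parallel squares only $(n-1)^2$ fit. Erd\H{o}s and Graham~\cite{EG} discovered that slightly tilted squares do much better: a square of any large side $x$ can be packed with waste $O(x^{7/11})$. After several improvements, including \cite{CG,WDL}, the exponent was brought down to $3/5$ by Bui~\cite{Bui} and McClenagan~\cite{McC}. Letting $x$ tend to $n$ from below gives $d(n)=O(n^{3/5})$.

Far less is known in the other direction. The classical lower bound of Roth and Vaughan~\cite{RV} on the waste has order $(x\|x\|)^{1/2}$, where $\|x\|$ is the distance from $x$ to the nearest integer. It vanishes as $x$ tends to $n$. Nagamochi~\cite{Nag} published the bound $d(n)\ge2$ for $n\ge 2$; Karaku\c{s}~\cite{Kar} recently found a counterexample to a lemma in that proof, and proved $d(n)\ge1$ independently of it. The inequality $d(n)\ge3$ was proved for $n=3$ by Kearney and Shiu~\cite{KS} and for $4\le n\le7$ by Bentz~\cite{Ben1,Ben2}, who suggested that it holds for all $n\ge3$. Friedman's survey~\cite{Fri} collects the small cases and conjectures that $d$ is non-decreasing. We know of no published proof that $d$ is unbounded. Our goal is to determine its order of growth (Table~\ref{tab}).

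\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
 & \textit{lower bound} & \textit{upper bound}\\ \hline
\textit{earlier work} & a constant \cite{Nag,Kar} & $O(n^{3/5})$ \cite{Bui,McC}\\ \hline
\textit{this paper} & $\Omega(n^{3/8})$, Thm.~\ref{thm:lower} & $O(n^{3/8})$, Thm.~\ref{thm:upper}
\end{tabular}
\caption{Bounds on $d(n)$ for large $n$.}\label{tab}
\end{table}

Our argument bears some resemblance to the ``patching'' idea that Caoduro and Seb\H{o}~\cite{CS} introduced for hitting rotated squares. They observe that a small hole in a covering does no harm, because a circle of Thales confines the corner of any square reaching across a short segment, and they compare the resulting gain to rounding in integer programming. We work with the holes of a packing. A similar circle, with an arbitrary inscribed angle, forces the squares on the two sides of a thin hole to be almost parallel. We can therefore count squares along a curve as if the hole were filled, and round the count at the end. The estimates we need are all proved here.

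The \emph{tilt} $\ph_S\in(-\pi/4,\pi/4]$ of a square $S$ is the angle that two of its sides make with the horizontal axis. The other two sides are called \emph{steep}. The centre of $S$ is denoted by $c(S)$. A unit square is \emph{in place} if $|\ph_S|\le\frac1{10}$ and both coordinates of $c(S)$ are within $\frac1{10}$ of $\Z+\frac12$. Otherwise it is \emph{displaced}. Most of our work goes into the following lemma:

\begin{lemma}\label{lem:stability}
A packing of $n^2-k$ unit squares in $[0,n]^2$, where $n$ and $k$ are positive integers, has $O(nk^{5/3})$ displaced squares.
\end{lemma}

On the other hand, if the packing fits in a smaller square and $k$ is small compared to $\sqrt n$, then most vertical lines have to cut off a corner of some square. An averaging argument turns this into $\Omega(n^2/k)$ displaced squares. Comparing the two counts, we get:

\begin{theorem}\label{thm:lower}
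There is a constant $c>0$ such that $s(n^2-k)=n$ for all integers $n\ge1$ and $0\le k\le cn^{3/8}$.
\end{theorem}

A construction shows that the exponent is exact:

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that, for every integer $n\ge2$, a square of side $n-\frac1n$ has a packing of size at least $n^2-Cn^{3/8}$.
\end{theorem}

Thus $d(n)=\Theta(n^{3/8})$. It also follows that the exponent $5/3$ in Lemma~\ref{lem:stability} cannot be lowered, since a smaller one would raise the exponent in Theorem~\ref{thm:lower}.

Section~\ref{sec:tools} sets up the framework and relates tilts to holes. Section~\ref{sec:rows} shows how to count across holes, and uses this to bound the total effect of small tilts. Section~\ref{sec:proofs} deduces Lemma~\ref{lem:stability} and Theorem~\ref{thm:lower}, and presents the construction for Theorem~\ref{thm:upper}. Section~\ref{sec:end} lists some open questions.

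\section{Framework and basic tools}\label{sec:tools}

Section~\ref{sub:holes} introduces a local measure of the holes and shows that it controls the angle between nearby squares. Section~\ref{sub:smooth} records the tilts and positions of the squares in smooth functions.

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for an absolute constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The disk of centre $p$ and radius $r$ is $B(p,r)$, the measure of a set $A$ is $|A|$, and $E(z):=e^{2\pi iz}$.

\subsection{Holes and angles}\label{sub:holes}

Until the end of Section~\ref{sub:lower}, fix a packing of $n^2-k$ unit squares in $Q:=[0,n]^2$, with $k\ge1$. Add to it all cells of the integer grid outside $Q$. We obtain a packing of the plane whose uncovered set $U\subseteq Q$ has area $k$. Define
\[
\rho(p):=\int_U\frac{dq}{(1+|p-q|^2)^2}.
\]
The kernel has integral $\pi$, and its logarithm is $2$-Lipschitz. Hence
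\begin{equation}\label{eq:rho}
\int_{\R^2}\rho=\pi k,\qquad \rho(p')\le e^{2|p-p'|}\rho(p),\qquad |U\cap B(p,3)|\lesssim\rho(p).
\end{equation}

The \emph{angle} between two squares $S,S'$ is the distance from $\ph_S-\ph_{S'}$ to $\frac\pi2\Z$. It satisfies the triangle inequality. The next statement is a form of the fundamental lemma of Roth and Vaughan~\cite{RV}; see also~\cite{Bui2}. We prove it by confining a point to a circle, a step that resembles \cite[Section~3.2]{CS}.

\begin{lemma}\label{lem:angle}
If two squares $S,S'$ of the packing meet $B(p,1)$, their angle is $O(\rho(p))$.
\end{lemma}

\begin{proof}
Translate the segment $[c(S),c(S')]$ perpendicularly to itself by an amount in $(-\frac12,\frac12)$. Each translate lies in $B(p,3)$ and joins the interior of $S$ to that of $S'$. By area, at most $62$ squares meet $B(p,3)$, so they have fewer than $250$ vertices. Discard the translates whose line passes within $\frac1{1000}$ of one of these vertices. This removes at most half of the translates, so some remaining one has uncovered length at most $2|U\cap B(p,3)|\lesssim\rho(p)$.

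Let $A,A'$ be consecutive squares along this segment, which leaves $A$ at $a$ and enters $A'$ at $a'$. Let $\alpha\in[0,\pi/2]$ be the angle between the sides containing $a$ and $a'$. If $\alpha>0$, the lines of these sides meet at a point $z$ on a circle of diameter $|a-a'|/\sin\alpha$ through $a$ and $a'$ (a single point if $a=a'$). If this diameter were less than $\frac1{1000}$, the two sides would cross at $z$, and $A$ and $A'$ would overlap. So the angle between $A$ and $A'$ is at most $\alpha\lesssim|a-a'|$. Summing along the segment proves the lemma.
\end{proof}

\subsection{Smoothing tilts and positions}\label{sub:smooth}

Fix a smooth radial function $\kappa\ge0$ with integral $1$, supported in $B(0,\frac1{10})$. Let $\gamma(\ph):=\tan\ph$ for $|\ph|\le\pi/8$, and extend $\gamma$ linearly to the value $0$ at $\pm\pi/4$. With $*$ denoting convolution, put
\[
t:=\kappa*\sum_S|\ph_S|\mathbf 1_S,\qquad \psi:=\kappa*\sum_S\gamma(\ph_S)\mathbf 1_S,\qquad\theta:=\arctan\psi .
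\]
These functions are smooth and vanish outside $[-1,n+1]^2$. Moreover, $|\psi|\le\min\{2t,\frac12\}$. For $R\ge1$, let $\eps_R(p):=\int_{B(p,4R)}\rho$.

\begin{lemma}\label{lem:smooth}
We have $|\nabla t|+|\nabla\psi|\lesssim\rho$, and $|\ph_S|=t(p)+O(\rho(p))$ whenever $S$ meets $B(p,1)$. Moreover, if $t(p)\le\frac1{10}$, then
\begin{itemize}
\item[(a)] $\ph_S=\theta(p)+O(\rho(p))$ for every $S$ meeting $B(p,1)$;
\item[(b)] $\ph_S=\theta(p)+O(\eps_R(p))$ for every $S$ meeting $B(p,3R)$.
\end{itemize}
\end{lemma}

\begin{proof}
If no square meets $B(p,1)$, then $t$ and $\psi$ vanish near $p$. Otherwise, let $S$ meet this disk. Both $|\ph|$ and $\gamma(\ph)$ extend to Lipschitz functions of period $\pi/2$. By Lemma~\ref{lem:angle} and \eqref{eq:rho}, the two sums above differ from the constants $|\ph_S|$ and $\gamma(\ph_S)$ by $O(\rho(p))$ in $L^1(B(p,1))$. Convolving with $\nabla\kappa$ gives the gradient bounds, and convolving with $\kappa$ gives
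\begin{equation}\label{eq:local}
|\ph_S|=t(p)+O(\rho(p)),\qquad\gamma(\ph_S)=\psi(p)+O(\rho(p)).
\end{equation}
Statement (a) is trivial unless $\rho(p)$ is below a small constant. In that case $|\ph_S|\le\pi/8$, so $\gamma(\ph_S)=\tan\ph_S$, and (a) follows.

By \eqref{eq:rho}, $\rho(z)\lesssim\int_{B(z,1)}\rho$ for all $z$. So for $q\in B(p,3R)$, both $\rho(q)$ and the integral of $\rho$ along $[p,q]$ are $O(\eps_R(p))$. Consequently, \eqref{eq:local} holds for every $S$ meeting $B(p,3R)$, with $\eps_R(p)$ in place of $\rho(p)$. Now (b) follows as (a) did.
\end{proof}

To record positions, let $e_S:=(\cos\ph_S,\sin\ph_S)$ and $e_S^\perp:=(-\sin\ph_S,\cos\ph_S)$. The coordinates
\[
u_S(q):=\tfrac12+\langle q-c(S),e_S\rangle,\qquad v_S(q):=\tfrac12+\langle q-c(S),e_S^\perp\rangle
\]
run from $0$ to $1$ on $S$. Define
\[
f:=\kappa*\sum_SE(u_S)\mathbf 1_S,\qquad g:=\kappa*\sum_SE(v_S)\mathbf 1_S .
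\]
Both are bounded and have bounded gradients. Let $\beta:=\iint\kappa(x,y)\cos(2\pi x)\,dx\,dy>\frac12$. Since $\kappa$ is radial,
\begin{equation}\label{eq:inside}
f(p)=\beta E(u_S(p))\ \text{ if }B(p,\tfrac1{10})\subseteq S,\qquad f(x,y)=\beta E(x)\ \text{ if }x\notin[-1,n+1].
\end{equation}
A clockwise quarter-turn of the packing about the centre of $Q$ preserves the tilts and turns $g$ into $f$. So \emph{every statement about $f$ has a counterpart for $g$, with the horizontal and vertical directions exchanged}.

\section{Counting across holes}\label{sec:rows}

Section~\ref{sub:patch} shows that $f$ makes one turn per unit of length along curves that follow the squares, even when they cross thin holes. Section~\ref{sub:slide} shows that the squares cannot slide in two directions at once. Section~\ref{sub:energy} combines these two facts.

\subsection{Patching rows}\label{sub:patch}

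\begin{lemma}[Patch]\label{lem:patch}
If $t(p)\le\frac1{10}$ and $e:=(\cos\theta(p),\sin\theta(p))$, then $\partial_ef(p)=2\pi if(p)+O(\rho(p))$.
\end{lemma}

\begin{proof}
The function $q\mapsto(E(u_S(q))-1)\kappa(p-q)$ vanishes on the steep sides of $S$. So its derivative in direction $e_S$ has integral zero over $S$, that is,
\[
2\pi i\int_SE(u_S(q))\,\kappa(p-q)\,dq=\int_S(E(u_S(q))-1)\,(\partial_{e_S}\kappa)(p-q)\,dq .
\]
Sum over $S$. By Lemma~\ref{lem:smooth}(a), replacing each $e_S$ by $e$ changes the sum by $O(\rho(p))$. Since $\partial_e\kappa$ has integral zero over the plane, we get
\[
2\pi if(p)=\partial_ef(p)+\int_U(\partial_e\kappa)(p-q)\,dq+O(\rho(p)).
\]
The last integral is $O(\rho(p))$ by \eqref{eq:rho}.
\end{proof}

A \emph{row} is the graph of a solution $Y:\R\to\R$ of $Y'(x)=\psi(x,Y(x))$. Each point $p=(x_0,y_0)$ lies on exactly one row. The \emph{cost} of this row and its \emph{excess} up to $p$ are
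\[
w(p):=\int_\R\rho(x,Y(x))\,dx,\qquad X(p):=\int_{-\infty}^{x_0}\Bigl(\sqrt{1+\psi(x,Y(x))^2}-1\Bigr)dx .
\]
Its \emph{total excess} is the last integral taken over $\R$. We put $\bar w:=\min\{w,1\}$.

Following the rows from the vertical line at $x_0$ to the one at $x_1$ defines a diffeomorphism between these lines. Its derivative is $\exp\int_{x_0}^{x_1}\partial_y\psi(x,Y(x))\,dx$. As $|\partial_y\psi|\lesssim\rho$,
\begin{equation}\label{eq:jac}
\frac{\partial Y(x_1)}{\partial y_0}\asymp1\qquad\text{whenever}\qquad\Bigl|\int_{x_0}^{x_1}\rho(x,Y(x))\,dx\Bigr|\le1 .
\end{equation}

\begin{lemma}[Rounding]\label{lem:rows}
There is a constant $c_0\in(0,1)$ with the following properties.
\begin{itemize}
\item[(a)] On a row of cost $w$, we have $|\psi|\le2t\lesssim w$.
\item[(b)] On a row of cost $w\le c_0$, every point $p=(x,y)$ satisfies $f(p)=\beta E(x+X(p))+O(w)$, and the total excess is within $O(w)$ of an integer.
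\item[(c)] For every $x_0$, we have $\int_\R\bar w(x_0,y)\,dy\lesssim k$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement (a) holds because $t$ vanishes far to the left and $|\nabla t|\lesssim\rho$. Choose $c_0$ so that $w\le c_0$ implies $t\le\frac1{10}$ on the row. By Lemma~\ref{lem:patch}, the derivative of $f\cdot E(-x-X)$ along such a row is $O(\rho)$. By \eqref{eq:inside}, this function equals $\beta$ far to the left and $\beta E(-X)$ far to the right. Both parts of (b) follow.

For (c), note that $\bar w(x_0,y)$ is at most the integral of $\rho(x_1,Y(x_1))$ over those $x_1$ that satisfy the condition in \eqref{eq:jac}. Integrate over $y$, and for each fixed $x_1$ change the variable from $y$ to $Y(x_1)$. By \eqref{eq:jac}, the result is $O(\int_{\R^2}\rho)=O(k)$.
\end{proof}

Two rows of small cost have almost the same excess, unless there is much waste between them:

\begin{lemma}\label{lem:compare}
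Let $p,p'$ lie on a vertical line, and let $I(p,p')$ be the integral of $\rho$ over the region between their rows. Then
\[
|f(p)-f(p')|\lesssim\bigl(\bar w(p)+\bar w(p')\bigr)\bigl(1+I(p,p')\bigr).
\]
\end{lemma}

\begin{proof}
Since $|f|\le1$, we may assume that both costs are at most $c_0$. Let $\alpha,\alpha'$ be the slopes of the two rows at some abscissa. Then
\[
\bigl|\sqrt{1+\alpha^2}-\sqrt{1+\alpha'^2}\bigr|\le(|\alpha|+|\alpha'|)\,|\alpha-\alpha'| .
\]
The first factor is $O(w(p)+w(p'))$ by Lemma~\ref{lem:rows}(a). The second is at most a constant times the integral of $\rho$ along the vertical segment between the rows. Integrating over the abscissa gives $|X(p)-X(p')|\lesssim(w(p)+w(p'))I(p,p')$, and Lemma~\ref{lem:rows}(b) concludes the proof.
\end{proof}

\subsection{Sliding in one direction only}\label{sub:slide}

In a tiling of the plane by parallel unit squares, the rows may be shifted against each other, or the columns may, but not both. This is the planar case of Keller's problem~\cite{Kel}. We need a quantitative version that tolerates holes. Its proof uses exponentials, as do classical arguments about tiling rectangles (see~\cite{Wag}). For $R\ge1$ and $\theta=\theta(p)$, put
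\[
\Delta_f(p):=\bigl|f(p+(0,R))-E(R\sin\theta)f(p)\bigr|,\qquad
\Delta_g(p):=\bigl|g(p+(R,0))-E(-R\sin\theta)g(p)\bigr|.
\]
Both quantities vanish in a perfect grid of tilt $\theta$. The first measures the shift of its rows, and the second the shift of its columns.

\begin{lemma}\label{lem:slide}
If $t(p)\le\frac1{10}$, then $\Delta_f(p)\,\Delta_g(p)\lesssim R^2\eps_R(p)$.
\end{lemma}

\begin{proof}
Write $\eps:=\eps_R(p)$ and $\delta:=R^2\eps$. We may assume that $\delta$ is below a small constant. Use coordinates $(\xi,\eta)$ with origin $p$ and axes rotated by $\theta$, and let $\Gamma:=[-2R,2R]^2$ in these coordinates. Recall that $\rho\lesssim\eps$ on $\Gamma$.

We first make the squares parallel. By Lemma~\ref{lem:smooth}(b), there is $\lambda=1-O(\eps)$ in $[\frac12,1]$ such that each square meeting $\Gamma$ contains a concentric square of side $\lambda$ and tilt exactly $\theta$. Call these the \emph{inner squares}, and let $U'$ be the part of $\Gamma$ that they leave uncovered. Then $U'$ has area $O(\eps)$ in each unit disk, and $|U'|\lesssim\delta$.

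Put $E_\lambda(z):=E(z/\lambda)$. On the inner square with lower left vertex $(\xi_S,\eta_S)$, let $a:=E_\lambda(-\xi_S)$ and $b:=E_\lambda(-\eta_S)$. On $U'$, let $a:=E_\lambda(-\xi)$ and $b:=E_\lambda(-\eta)$. On the inner square of $S$ we have $aE_\lambda(\xi)=E(u_S)+O(\eps)$ and $bE_\lambda(\eta)=E(v_S)+O(\eps)$. Therefore, in $B(p,R)$,
\begin{equation}\label{eq:fg}
f=\kappa*(aE_\lambda(\xi))+O(\eps),\qquad g=\kappa*(bE_\lambda(\eta))+O(\eps).
\end{equation}

On almost every line $\eta=\text{const}$, the function $a$ is continuous within $\Gamma$, because $E_\lambda$ has period $\lambda$. Its derivative is zero in the inner squares and has modulus at most $4\pi$ in $U'$. So $a$ differs from $a_0(\eta):=a(0,\eta)$ by at most $4\pi$ times the length of $U'$ on that line. The same reasoning applies to $b$ and $b_0(\xi):=b(\xi,0)$. Hence, for every measurable $D\subseteq\Gamma$ of diameter at most $1$,
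\begin{equation}\label{eq:ab}
\int_D\bigl(|a-a_0|+|b-b_0|\bigr)\lesssim\delta .
\end{equation}
Let $\kappa_0(z):=\int\kappa(z',z)E_\lambda(-z')\,dz'$, and form the one-dimensional convolutions $a_1:=\kappa_0*a_0$ and $b_1:=\kappa_0*b_0$. Substitute \eqref{eq:ab} in \eqref{eq:fg}, and use that $E_\lambda(z)=E(z)+O(R\eps)$ for $|z|\le R$. In $B(p,R)$ we obtain
\[
f=E(\xi)\,a_1(\eta)+O(\delta),\qquad g=E(\eta)\,b_1(\xi)+O(\delta).
\]
With $r:=R\cos\theta$, the points $p+(0,R)$ and $p+(R,0)$ have coordinates $(R\sin\theta,r)$ and $(r,-R\sin\theta)$. So it remains to prove that
\[
P:=(a_1(r)-a_1(0))\,(b_1(r)-b_1(0))=O(\delta).
\]

Let $\zeta$ be the compactly supported function with $\zeta'(z)=\kappa_0(r-z)-\kappa_0(-z)$. Both $\zeta$ and $\zeta'$ are $O(1)$. Put
\[
Z:=\zeta(\xi)\zeta(\eta),\qquad\widetilde Z:=Z\cdot E_\lambda(-\xi-\eta).
\]
These functions are supported in $\Gamma$, and their mixed derivatives are $O(1)$. Moreover, $\partial_\xi\partial_\eta Z$ is supported in four sets of diameter less than $1$. By \eqref{eq:ab},
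\[
P=\int a_0b_0\,\partial_\xi\partial_\eta Z=\int ab\,\partial_\xi\partial_\eta Z+O(\delta).
\]
The integral of a mixed derivative over an inner square is the alternating sum of the values at its vertices. At all four vertices, $E_\lambda(-\xi-\eta)$ equals the constant value of $ab$ on that square. So \emph{$ab\,\partial_\xi\partial_\eta Z$ and $\partial_\xi\partial_\eta\widetilde Z$ have the same integral over each inner square}. The latter function has integral zero over the plane. Hence $P=O(|U'|+\delta)=O(\delta)$.
\end{proof}

\subsection{Summing the small tilts}\label{sub:energy}

Since $\psi$ has compact support and $|\nabla\psi|\lesssim\rho$,
\begin{equation}\label{eq:sup}
\int\sup_y|\psi(x,y)|\,dx\lesssim k,\qquad\int\sup_x|\psi(x,y)|\,dy\lesssim k.
\end{equation}
Multiplying these, as in the usual proof of the Gagliardo--Nirenberg inequality, gives $\int\psi^2\lesssim k^2$. This would already lead to $d(n)=\Omega(n^{1/3})$. Lemma~\ref{lem:slide} provides the saving needed for the exact exponent.

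\begin{proposition}\label{prop:energy}
Let $t_0:=\frac1{10}k^{-2/3}$. Then $\displaystyle\int_{\{t\le t_0\}}\psi^2\lesssim k^{5/3}$.
\end{proposition}

\begin{proof}
Take $R:=k^{1/3}$. For a point $p$, let $p':=p+(0,R)$ and
\[
J(p):=\bar w(p)+\bar w(p')+Rt_0\,I(p,p').
\]
As $p$ runs over a vertical line, a given point of the plane lies between the rows of $p$ and $p'$ for an interval of length $R$. So $I(p,p')$ has integral $\pi kR$ over this line. By Lemma~\ref{lem:rows}(c), for every $x$,
\begin{equation}\label{eq:J}
\int J(x,y)\,dy\lesssim k+R^2t_0k\lesssim k .
\end{equation}

Suppose that $t(p)\le t_0$. We claim that
\begin{equation}\label{eq:point}
R|\psi(p)|\lesssim\Delta_f(p)+J(p).
\end{equation}
If $I(p,p')>1$, this follows from $|\psi(p)|\le2t_0$. Assume now that $I(p,p')\le1$. Since $R|\psi(p)|\le\frac15$, we have $R|\psi(p)|\lesssim|E(R\sin\theta)-1|$. Lemma~\ref{lem:rows}(b) gives $\beta\le|f(p)|+O(\bar w(p))$, an inequality that is trivial if $w(p)>c_0$. Therefore
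\[
R|\psi(p)|\lesssim|E(R\sin\theta)f(p)-f(p)|+\bar w(p)\le\Delta_f(p)+|f(p')-f(p)|+\bar w(p),
\]
and Lemma~\ref{lem:compare} yields \eqref{eq:point}.

By the quarter-turn symmetry, we also have $R|\psi(p)|\lesssim\Delta_g(p)+J'(p)$, where $J'\ge0$ has integral $O(k)$ over every horizontal line. By Lemma~\ref{lem:slide}, one of $\Delta_f(p)$ and $\Delta_g(p)$ is $O(R\sqrt{\eps_R(p)})$. Thus $|\psi|\lesssim\sqrt{\eps_R}+(J+J')/R$ on $\{t\le t_0\}$. Considering which of the two terms is larger, we get there
\[
\psi^2\lesssim\eps_R+\frac{|\psi|\,(J+J')}R .
\]
The integral of $\eps_R$ over the plane is $O(R^2k)$. By \eqref{eq:sup} and \eqref{eq:J}, the integral of $|\psi|J$ is $O(k^2)$, and the same holds for $|\psi|J'$. The total is $O(R^2k+k^2/R)=O(k^{5/3})$.
\end{proof}

\section{Deducing the bounds}\label{sec:proofs}

Section~\ref{sub:stability} proves Lemma~\ref{lem:stability}, and Section~\ref{sub:lower} derives Theorem~\ref{thm:lower} from it. Section~\ref{sub:upper}, which can be read independently, proves Theorem~\ref{thm:upper}.

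\subsection{Counting displaced squares}\label{sub:stability}

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
Let $w_0:=c_1k^{-2/3}$, where $c_1\le c_0$ is a sufficiently small positive constant. By Lemma~\ref{lem:rows}(a), every row of cost at most $w_0$ lies in $\{t\le t_0\}$. Call a row \emph{expensive} if its cost exceeds $w_0$. Any other row is \emph{long} if its total excess is at least $\frac12$, and \emph{short} otherwise.

\medskip\noindent\textbf{Claim 1}: The expensive and the long rows cover an area $O(nk^{5/3})$ of $Q$.

\smallskip\noindent\emph{Proof of Claim.}
Fix a vertical line. By Lemma~\ref{lem:rows}(c), the expensive rows meet it in a set of measure $O(k/w_0)=O(k^{5/3})$. Let $A$ be the set where the long rows meet it. Since $\sqrt{1+\psi^2}-1\le\psi^2/2$, each long row satisfies $\int\psi(x,Y(x))^2\,dx\ge1$. Integrate over $A$ and change variables using \eqref{eq:jac}. By Proposition~\ref{prop:energy},
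\[
|A|\lesssim\int_{\{t\le t_0\}}\psi^2\lesssim k^{5/3}.
\]
Integrating over the vertical lines that meet $Q$ proves the claim.

\medskip\noindent\textbf{Claim 2}: If a short row meets $B(c(S),\frac14)$, then $|\ph_S|\le\frac1{10}$ and the abscissa of $c(S)$ is within $\frac1{10}$ of $\Z+\frac12$.

\smallskip\noindent\emph{Proof of Claim.}
Let $p=(x,y)$ be a common point of the row and the disk, and let $x_S$ be the abscissa of $c(S)$. The total excess is less than $\frac12$ and within $O(w_0)$ of an integer, so it is $O(w_0)$. By Lemma~\ref{lem:rows}(b), $f(p)=\beta E(x)+O(w_0)$. On the other hand, $B(p,\frac1{10})\subseteq S$. So $|\ph_S|=t(p)\lesssim w_0$, and \eqref{eq:inside} gives $f(p)=\beta E(\frac12+x-x_S)+O(w_0)$. Hence $E(\frac12-x_S)=1+O(w_0)$, and the claim holds if $c_1$ is small enough.

\medskip
The disks $B(c(S),\frac14)$ are pairwise disjoint. By Claim~1, only $O(nk^{5/3})$ of those in $Q$ avoid all short rows. So all the other squares satisfy the conclusion of Claim~2. The ordinates of the centres are handled by the quarter-turn symmetry.
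\end{proof}

\subsection{Cutting corners}\label{sub:lower}

A vertical line that meets a unit square $S$ but neither of its steep sides cuts it in a chord of length $1/\cos\ph_S\ge1$. Counting such chords is a familiar tool for small packings (see, for example, \cite{Ben1}). Here it shows that a smaller container needs many displaced squares.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $n^2-k$ unit squares are packed in $[0,L]^2$ with $L<n$. Then $k\ge1$, and we regard them as a packing of $Q$. We must prove that $k\gtrsim n^{3/8}$, so we may assume that $k\le c_2\sqrt n$ for a small constant $c_2>0$.

Let $G$ be the set of those $x\in[0,n]$ for which
\begin{itemize}
\item[(i)] $\|x\|\ge\frac14$,
\item[(ii)] $\int\rho(x,y)\,dy\le4\pi k/n$, and
\item[(iii)] the segment $\{x\}\times[0,n]$ has uncovered length less than $\frac12$.
\end{itemize}
These conditions fail on sets of measure at most $n/2$, $n/4$ and $2k$, respectively. Hence $|G|\ge n/8$.

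Fix $x\in G$. By (ii), \eqref{eq:rho} and $|\nabla t|\lesssim\rho$, both $\rho$ and $t$ are $O(k/n)$ on the vertical line at $x$. By Lemma~\ref{lem:smooth}, every square meeting this line has tilt $O(k/n)$.

\emph{This line meets a steep side of one of the $n^2-k$ squares.} Indeed, otherwise each of its chords in these squares has length between $1$ and $1+O(k^2/n^2)$. As $L<n$, there are at most $n-1$ chords. Their total length is then at most $n-1+O(k^2/n)\le n-\frac12$, contradicting (iii).

The abscissae on a steep side of a square in place are within $\frac1{10}+\frac12(1-\cos\frac1{10})+\frac12\sin\frac1{10}<\frac14$ of an integer. So, by (i), the square we have found is displaced. Thus $G$ is covered by the horizontal projections of the steep sides of displaced squares of tilt $O(k/n)$. Each such projection has length $O(k/n)$, so there are $\Omega(n^2/k)$ displaced squares. By Lemma~\ref{lem:stability},
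\[
n^2/k\lesssim nk^{5/3},\qquad\text{that is,}\qquad k\gtrsim n^{3/8}.\qedhere
\]
\end{proof}

\subsection{Constructing the packings}\label{sub:upper}

Following Erd\H{o}s and Graham~\cite{EG}, we fill most of the container with a grid, and two remaining rectangles of width about $h$ with tilted stacks of squares. For a general container, these stacks have tilt of order $h^{-1/2}$. Just below an integer, a tilt of order $1/h$ suffices. The difficulty is to fill the almost rectangular trapezoids left at the ends.

For this we use the quadrilateral of Bui~\cite[Section~3]{Bui}; McClenagan~\cite{McC} has a similar one. Lemmas~\ref{lem:ramp} and~\ref{lem:trap} are essentially from \cite[Sections~3 and~4]{Bui}, and we prove them in the form we need.

Consider a wedge $\{(x,y):0\le x\le b+\sigma y\}$, and call its slanted side the \emph{wall}. Let a line $y=y_0+\tau x$, the \emph{floor}, meet the wall at abscissa $x_0\ge1$. Define
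\begin{equation}\label{eq:mr}
q:=\sqrt{1+\tau^2},\qquad m:=\lceil qx_0-\tau\rceil,\qquad r:=m-(qx_0-\tau)\in[0,1).
\end{equation}

\begin{lemma}[Ramp]\label{lem:ramp}
Suppose that $0<\tau^3\le\sigma\le\tau\le\frac1{10}$. There is a line $y=y_1+\tau'x$, the \emph{ceiling}, such that
\begin{itemize}
\item[(a)] $m\tau^2/\sigma\lesssim y_1-y_0\lesssim(m\tau^2+1)/\sigma$;
\item[(b)] $\tau\le\tau'\le2\tau$ and $1/\tau-1/\tau'\le(y_1-y_0)/(2m)$;
\item[(c)] the ceiling meets the wall at abscissa $m+O(\tau)$;
\item[(d)] the part of the wedge between floor and ceiling, the \emph{ramp}, has a packing with waste $O((y_1-y_0+m)\tau+r/\sigma+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu:=q-1$ and $\lambda:=\sigma q^2/(1-\sigma\tau)$. Then $\tau^2/3\le\mu\le\tau^2/2$ and $\sigma\le\lambda\le2\sigma$. For $1\le j\le m$ put $i_j:=\lceil(r+j\mu)/\lambda\rceil$, and define
\[
\tau':=\tau+\mu^2/\lambda,\qquad y_1:=y_0+i_m+r\mu/\lambda+\mu+\tau'.
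\]
Statement (a) is immediate. Statement (b) follows from $\mu^2/\lambda\le\tau^4/(4\sigma)\le\tau$ and $y_1-y_0\ge m\mu/\lambda$.

The lines $\ell_i:y=y_0+\tau x+iq$ are spaced at distance $1$. The line $\ell_i$ meets the wall at the abscissa $x_i$ given by $qx_i=qx_0+i\lambda$. So its length from abscissa $j$ to the wall is
\begin{equation}\label{eq:length}
q(x_i-j)=(m-j)+\tau+(i\lambda-r-j\mu).
\end{equation}

\emph{Tilted stacks.} For $0\le i<i_m$, let $j(i):=\max\{0,\lfloor(i\lambda-r)/\mu\rfloor\}$, which is the number of indices $j$ with $i_j\le i$. Let $A_i$ be the part of the wedge between $\ell_i$ and $\ell_{i+1}$ with $x\ge j(i)$. This is a trapezoid whose upper side is longer than its lower side by $\lambda$. Measured in the direction of $\ell_i$, the upper side starts $\tau$ later than the lower one, and it also ends later. If $i\lambda\ge r$, then the last bracket of \eqref{eq:length} lies in $[0,\mu)$ for $j=j(i)$. So $A_i$ holds $m-j(i)$ squares, with waste at most $\tau+\mu+\lambda/2\lesssim\tau$. For the $\lceil r/\lambda\rceil$ other values of $i$, it holds $m-1$ squares, with waste $O(1)$.

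\emph{Vertical stacks.} For $1\le j\le m$, let $V_j$ be the part of the strip $j-1\le x\le j$ between $\ell_{i_j}$ and the ceiling. By \eqref{eq:length}, $x_{i_j}>j$, so $V_j$ lies in the wedge. The height from the highest point of its bottom to the lowest point of its top is
\[
y_1+\tau'(j-1)-(y_0+\tau j+i_jq)=(i_m-i_j)+\mu\Bigl(1+\frac{r+j\mu}\lambda-i_j\Bigr).
\]
The last term lies in $(0,\mu]$. So $V_j$ holds $i_m-i_j$ squares, with waste $O(\tau)$.

In the strip $j-1\le x\le j$, the sets $A_i$ fill the wedge exactly from the floor up to $\ell_{i_j}$. For $x\ge m$ they fill it up to $\ell_{i_m}$, which lies below the ceiling there. Hence the sets $A_i$ and $V_j$ partition the ramp, except for the part above $\ell_{i_m}$ with $x\ge m$. At $x=m$ the ceiling is $O(\tau)$ above $\ell_{i_m}$, and $x_{i_m}=m+O(\tau)$ by \eqref{eq:length}. So this part has diameter $O(\tau)$, which proves (c). Adding up the wastes and using $i_m\le y_1-y_0$ gives (d).
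\end{proof}

Let $T(H,b,\sigma):=\{(x,y):0\le y\le H,\ 0\le x\le b+\sigma y\}$. In the next lemma, the constant of the conclusion depends on those of the hypotheses.

\begin{lemma}\label{lem:trap}
If $\sigma\asymp H^{-1/2}$ and $2H^{3/4}\le b\lesssim H^{3/4}$, then $T(H,b,\sigma)$ has a packing with waste $O(H^{3/4})$.
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Start with the floor $y=H^{-1/4}x$. Apply Lemma~\ref{lem:ramp} repeatedly, using each ceiling as the next floor, and stop before the first ramp that is not contained in the trapezoid. Throughout, $H^{3/4}\le m\lesssim H^{3/4}$. By (b), the accepted ramps decrease $1/\tau$ by at most $\frac12H^{1/4}$ in total. So every floor has slope between $H^{-1/4}$ and $2H^{-1/4}$, and the lemma remains applicable.

By (a), each ramp has $y_1-y_0\asymp H^{3/4}$, so there are $O(H^{1/4})$ ramps. By (d), each has waste $O(H^{1/2})$. The two regions left at the bottom and at the top are convex and have perimeter $O(H^{3/4})$. Packing them with the grid cells they contain wastes $O(H^{3/4})$.
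\end{proof}

We now turn to a wall with $\sigma\asymp1/h$. Here the term $r/\sigma$ would be far too large, so we tune a single ramp to have $r=0$.

\begin{lemma}\label{lem:end}
There is a constant $K$ with the following property. Let $h$ be large, $m:=\lceil h^{4/5}\rceil$ and $D:=Kh^{3/5}$. If $h-1\le h'\le h$, $3/h\le\sigma\le5/h$ and $b:=m-\sigma(h'-D)$, then $T(h',b,\sigma)$ has a packing with waste $O(h^{3/5})$.
\end{lemma}

\begin{proof}
Consider the floors $y=D+\tau x$ with $0\le\tau\le4m^{-1/2}$. For large $h$, each of them meets the wall at an abscissa $x_0\in[m-5,m-2]$. The quantity $qx_0-\tau$ is less than $m$ for $\tau=0$, and at least $m+3-o(1)$ for $\tau=4m^{-1/2}$. Choose $\tau$ so that it equals $m$. Then \eqref{eq:mr} gives this same $m$, and $r=0$. Moreover, $(q-1)x_0\ge2$ implies $\tau\ge2m^{-1/2}$. Thus $\tau\asymp h^{-2/5}$, and Lemma~\ref{lem:ramp} applies. By (a) and (d), the ramp has waste $O(h\tau)=O(h^{3/5})$.

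The wall has abscissa $m$ at height $h'-D$. By (c), the ceiling meets it at height $h'-D+O(\tau/\sigma)$. This error is $O(h^{3/5})$, with a constant independent of $K$. Choose $K$ so that both the error and $2m^{3/4}$ are at most $D/2$. Then, within the wedge, the ceiling lies between the heights $h'-2D$ and $h'-D/2$.

It remains to pack the regions below the floor and above the ceiling. Their parts with $x\le m-5$ are right trapezoids. Each is congruent to some $T(m-5,b',\sigma')$ with $D/2\le b'\le2D$ and $\sigma'\in\{\tau,\tau'\}$. By Lemma~\ref{lem:trap}, they can be packed with waste $O(m^{3/4})=O(h^{3/5})$. The parts with $x>m-5$ have area $O(D)$, and we leave them empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $n$ is large. Put $L:=n-\frac1n$, $h:=\lceil n^{5/8}\rceil$ and $h':=h-\frac1n$, and let $m$ and $D$ be as in Lemma~\ref{lem:end}. Place an $(n-h)\times(n-h)$ grid in a corner of the square of side $L$. The rest splits into two rectangles, each congruent to $[0,\Lambda]\times[0,h']$ with $n-h\le\Lambda\le n$.

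For $\sigma\in[3/h,5/h]$, remove from such a rectangle the trapezoid of Lemma~\ref{lem:end} and its image under the half-turn about the centre of the rectangle. A parallelogram remains, whose slanted sides are at distance
\[
\frac{\Lambda-2m+\sigma(h'-2D)}{\sqrt{1+\sigma^2}} .
\]
Since $n/h^2$ and $D/h$ tend to zero, this distance changes by $2-o(1)$ as $\sigma$ goes from $3/h$ to $5/h$. Choose $\sigma$ so that it is an integer, and cut the parallelogram into slanted strips of width $1$.

A stack of $h$ squares parallel to these strips has vertical extent
\[
\frac{h+\sigma}{\sqrt{1+\sigma^2}}=h+\sigma-\frac{h\sigma^2}2+O(h^{-3})\le h-\frac3{2h}+O(h^{-3})\le h'.
\]
So each strip holds $h$ squares, with waste $h'\sqrt{1+\sigma^2}-h=O(1/h)$. Pack the four trapezoids by Lemma~\ref{lem:end}. The total waste is
\[
O(n/h+h^{3/5})=O(n^{3/8}).
\]
As $L^2\ge n^2-2$, we have packed $n^2-O(n^{3/8})$ squares.
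\end{proof}

\section{Conclusion and open questions}\label{sec:end}

Theorems~\ref{thm:lower} and~\ref{thm:upper} determine $d(n)$ up to a constant factor. We have not computed the constants, and the two proofs give no reason to expect that theirs are close.

\begin{question}
Does $d(n)/n^{3/8}$ tend to a limit?
\end{question}

Theorem~\ref{thm:lower} shows that $s(n^2-3)=n$ has only finitely many exceptions, but in its present form it does not decide any particular small case. Similarly, for each fixed $k$ it proves Friedman's conjectured implication, that $s(n^2-k)=n$ forces $s((n+1)^2-k)=n+1$, for all but finitely many $n$. It does not give the full conjecture~\cite{Fri}:

\begin{question}
Is $d(n+1)\ge d(n)$ for every $n$?
\end{question}

Finally, Lemma~\ref{lem:slide} reflects the simple structure of planar tilings. In space, columns of unit cubes in three different directions can slide within the same tiling.

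\begin{question}
What is the order of the largest $k$ such that $n^3-k$ unit cubes do not fit in any cube of side less than $n$?
\end{question}

\end{document}
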